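\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BR}{m^{\operatorname{BR}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Ratner's theorems for circle packings]{Ratner's measure classification and equidistribution for Kleinian circle packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the ergodic Radon measures of a one-parameter unipotent flow on $\Gamma\backslash\operatorname{PSL}_2(\C)$ for an infinite family of Zariski dense groups $\Gamma$ of infinite covolume. These are the convex cocompact subgroups of cocompact arithmetic lattices whose limit sets are packings of well separated circles. We deduce that every horocycle based at the limit set, apart from the evident exceptions, is equidistributed for the Burger--Roblin measure, and we obtain an equidistribution law for the small circles of the packing along every non-periodic line. We also show that the classification is false for general convex cocompact groups, even when the critical exponent is close to $2$.
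\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal P$ be a locally finite circle packing in $\C$ which consists of finitely many orbits of a Kleinian group $\Gamma<G=\operatorname{PSL}_2(\C)$.\footnote{The groups denoted by $\Gamma$ are always torsion-free.} For a bounded set $E\subset\C$, let $N_T(\mathcal P,E)$ be the number of circles of $\mathcal P$ that meet $E$ and have curvature less than $T$. Suppose that $\Gamma$ is geometrically finite, with limit set $\Lambda$ and critical exponent $\delta>1$. Oh and Shah \cite{OS} proved that
\[
N_T(\mathcal P,E)\sim c\,\omega_\Gamma(E)\,T^{\delta}
\]
for a certain measure $\omega_\Gamma$ on $\Lambda$ and all regular regions $E$, and Pan \cite{Pan} obtained a power saving in this formula.

If $E$ is a line segment, then $\omega_\Gamma(E)=0$, and these theorems do not describe the circles that meet $E$. The reason is dynamical. Put $X=\Gamma\backslash G$ and
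\[
n_z=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad u_t=n_t,\qquad v_t=n_{it},\qquad a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix}
\]
for $z\in\C$ and $t\in\R$. Call the corresponding groups $N$, $U$, $V$ and $A$. A region of the plane gives a piece of an orbit of the horospherical group $N$, and the $N$-invariant Radon measures were classified by Burger, Roblin and Winter \cite{Bu,Ro,Wi}. For a Zariski dense convex cocompact group, the only one on
\[
X_+=\{[g]\in X: g(\infty)\in\Lambda\}
\]
is the Burger--Roblin measure $\BR$. A segment gives only a piece of a $U$-orbit.

When $\Gamma$ is a lattice, Ratner \cite{Ra1,Ra2} described the orbit closures of $U$, its finite invariant measures, and the distribution of each orbit. In infinite volume, McMullen, Mohammadi and Oh \cite{MMO1,MMO2} described the orbit closures when the convex core is compact with totally geodesic boundary; see also \cite{LO,KL} and the survey \cite{Oh}. Mohammadi and Oh \cite{MO1} proved that $\BR$ is $U$-ergodic for convex cocompact groups with $\delta>1$; see also \cite{MS}. They also obtained measure classifications for the diagonal action of a horospherical group on a product \cite{MO2,MO3}. As far as we know, the $U$-invariant Radon measures on $X$ had not been classified for any Zariski dense $\Gamma$ of infinite covolume.

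In this paper we give such a classification. We call $\Gamma$ a \emph{carpet group} if it is convex cocompact and $\hat\C-\Lambda$ is a union of infinitely many round open discs with disjoint closures. The boundaries of these discs form a packing $\mathcal P$. The \emph{separation} of $\Gamma$ is the least distance in $\mathbb H^3$ between the geodesic planes spanned by two circles of $\mathcal P$.

A circle is \emph{periodic} if its stabilizer in $\Gamma$ is non-elementary. With $H=\operatorname{PSL}_2(\R)$, an orbit $Y=[g]H$ is periodic if the circle $g(\hat\R)$ is periodic.

\begin{thm}\label{class}
Let $\Gamma$ be a carpet group of separation at least $18$ which is contained in a cocompact arithmetic lattice. Up to a scalar, every ergodic $U$-invariant Radon measure on $X$ is one of the following:
\begin{enumerate}
\item the length measure on a closed $U$-orbit;
\item the translate, by an element of $V$, of the Burger--Roblin measure of a closed periodic $H$-orbit;
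\item the measure $\BR$.
\end{enumerate}
\end{thm}

Every cocompact arithmetic lattice whose quotient contains a closed totally geodesic surface has infinitely many such subgroups. Indeed, by separability \cite{Lo}, the surface has a finite cover which embeds in a finite cover of the quotient with as wide a collar as we please. We take the fundamental group of a component of its complement.

\subsection*{Equidistribution along every line}
Let $\mathcal S$ be the union of the sets $YV$ over the countably many periodic orbits $Y$.

\begin{thm}\label{equi}
Let $\Gamma$ be as in Theorem \ref{class}, and let $f_1,f_2\in C_c(X)$ with $\BR(f_2)\neq0$.
\begin{enumerate}
\item For every $x\in X_+-\mathcal S$,
\[
\lim_{T\to\infty}\frac{\int_{-T}^Tf_1(xu_t)\,dt}{\int_{-T}^Tf_2(xu_t)\,dt}=\frac{\BR(f_1)}{\BR(f_2)}.
\]
\item Suppose that $g(0),g(\infty)\in\Lambda$ and that $g(\hat\R)$ is not periodic. For every compact interval $I$ with $0$ in its interior,
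\[
\lim_{s\to\infty}\frac{\int_If_1([g]u_ta_{-s})\,dt}{\int_If_2([g]u_ta_{-s})\,dt}=\frac{\BR(f_1)}{\BR(f_2)}.
\]
\end{enumerate}
\end{thm}

These are the analogues of the equidistribution theorems of Ratner \cite{Ra2} and Shah \cite{Sh}. They imply that an individual line cuts the small circles at the same angles as a random line does.

\begin{cor}\label{lines}
Let $\Gamma$ be as in Theorem \ref{class}, with $\infty\in\Lambda$. Let $E$ be a segment of a non-periodic line, and suppose that the interior of $E$ meets $\Lambda$. To each circle counted by $N_T(\mathcal P,E)$ assign the signed distance from its center to the line, divided by its radius. As $T\to\infty$, these numbers become uniformly distributed in $[-1,1]$.
\end{cor}

\subsection*{Arbitrary subgroups of a lattice}
Call an ergodic $U$-invariant Radon measure $\mu$ \emph{recurrent} if it is not carried by a single $U$-orbit. Its \emph{return exponent} is
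\[
\kappa(\mu)=\liminf_{T\to\infty}\frac{\log\Leb\{|t|\le T:xu_t\in\Omega\}}{\log T},
\]
where $0<\mu(\Omega)<\infty$ and $x$ is $\mu$-typical. By Hopf's ratio ergodic theorem it does not depend on these choices. Finite measures have exponent $1$. Theorem \ref{class} rests on the following result, in which $\Gamma$ need be neither arithmetic nor finitely generated.

\begin{thm}\label{rigid}
For every cocompact lattice $\Gamma_0<G$ there is $\kappa_*<1$ with the following property. Let $\Gamma<\Gamma_0$, and let $\mu$ be a recurrent measure on $\Gamma\backslash G$ with $\kappa(\mu)\ge\kappa_*$. Then either $\mu$ is carried by $Yv$ for a periodic orbit $Y$ and some $v\in V$, or every element of $V$ maps $\mu$ to a multiple of itself.

If $\Gamma_0$ is arithmetic and has a non-elementary Fuchsian subgroup, one can take $\kappa_*=0.99$.
\end{thm}

\subsection*{Failure of the classification in general}
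We do not know whether the assumptions of separation and arithmeticity can be removed from Theorem \ref{class}. Convex cocompactness together with a large critical exponent is, however, not enough.

\begin{thm}\label{exotic}
There are Zariski dense convex cocompact groups $\Gamma$, with $\delta$ arbitrarily close to $2$, which have no periodic circle and for which $X$ carries uncountably many mutually singular recurrent measures.
\end{thm}

For these groups the list in Theorem \ref{class} would allow only one recurrent measure. Exotic horocycle invariant measures on geometrically infinite surfaces were constructed by Dal'Bo, Farre, Landesberg and Minsky \cite{DFLM}.

\subsection*{On the proofs of Theorems \ref{class}--\ref{exotic}}
Ratner's method compares two nearby generic orbits at the time when they drift apart. For an infinite measure, the visits to a compact set near that time may be a negligible part of all the visits so far, and then the comparison gives nothing. For $\BR$ this difficulty is overcome by the window theorem of \cite{MO1}, but no such estimate is available for an unknown measure.

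Our approach is to count scales instead. If $\kappa(\mu)$ is close to $1$, the comparison works at most scales. If it never produces a symmetry in the direction of $V$, then at each of those scales nearby generic points differ almost exactly by an element of $H$. The remaining scales are so few that the generic points can be covered by a small number of dynamical boxes. A long orbit must then visit one box many times, and this produces a periodic circle.

The last step is a closing lemma of the kind used in \cite{EMV,LM}. Theorem \ref{equi} adapts the linearization method of Dani and Margulis \cite{DM} to the fractal set of return times. Theorem \ref{exotic} is a geometric form of cutting and stacking.

\section{Preliminaries}

\subsection{Notations}
None of our groups contains a parabolic element. For $x=[g]\in X$ let $\Lambda_x=g^{-1}\Lambda\cap\C$. This set varies continuously with $x$, and
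\[
\Lambda_{xn_z}=\Lambda_x-z,\qquad \Lambda_{xa_s}=e^{-s}\Lambda_x.
\]
Put $\Omega_R=\{x\in X_+:\dist(0,\Lambda_x)\le R\}$. If $\Gamma$ is convex cocompact, these sets are compact and their relative interiors exhaust $X_+$. Moreover the $U$-orbit of a point outside $X_+$ leaves every compact set.

Let $\mathcal V$ be the four-dimensional real space of Hermitian forms, written as functions $p(z)=\alpha|z|^2+\Re(\beta z)+\alpha'$. The natural representation $\pi$ of $G$ on $\mathcal V$ preserves the form $\langle p,p\rangle=|\beta|^2-4\alpha\alpha'$, of signature $(3,1)$. To the circle $C$ with center $z_0$ and radius $r$ we attach the unit vector
\[
p_C(z)=\pm\frac{|z-z_0|^2-r^2}{2r}.
\]
For a line, $p_C$ is the signed distance. Then $\pi(g)p_C=\pm p_{gC}$ and $\dist(z,C)\le2|p_C(z)|$. The stabilizer of $p_0(z)=\Im z$ is $H$. The identity $g^{T}Jg=J$, where $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, gives
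\begin{equation}\label{almost}
\|\pi(g)p_0-p_0\|\ll\|g\|\,\|\Im g\|.
\end{equation}

A vector fixed by a non-elementary group is orthogonal to the null eigenvectors of its loxodromic elements. So the fixed space of such a group is either zero or $\R p_C$ for a circle $C$.

\subsection{Measures on $\Gamma\backslash G$}
An ergodic $U$-invariant Radon measure which is not recurrent is the length measure on a closed orbit that spends finite time in each compact set. A recurrent measure is conservative, so Hopf's theorem applies to it in both time directions. We use the following results.

\begin{thm}[\cite{Bu,Ro,Wi}]\label{known}
\begin{enumerate}
\item If $\Delta<H$ is non-elementary and convex cocompact, its Burger--Roblin measure is the only recurrent measure on $\Delta\backslash H$, up to a scalar.
\item If $\Gamma<G$ is Zariski dense and convex cocompact, then $\BR$ is the only $N$-invariant Radon measure on $X_+$, up to a scalar. Elements of $A$ map it to multiples of itself.
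\end{enumerate}
\end{thm}

A periodic circle is determined by three fixed points of elements of $\Gamma$, so there are countably many. Note that $[g]\in\mathcal S$ if and only if $g$ maps some horizontal line to a periodic circle.

\begin{lem}\label{sing}
A recurrent measure $\mu$ with $\mu(\mathcal S)>0$ is carried by $Yv$ for one periodic orbit $Y$ and one $v\in V$.
\end{lem}

\begin{proof}
For $\xi\in\hat\C$, the set $X_\xi=\{[g]:g(\infty)=\xi\}$ is a copy of $\Delta\backslash P$, where $P$ is the stabilizer of $\infty$ and $\Delta$ is trivial or cyclic loxodromic. The group $U$ acts properly on $\Delta\backslash P$. Hence an ergodic measure on $X_\xi$ is carried by one orbit, and so $\mu(X_\xi)=0$.

Discard the sets $X_\xi$ for the countably many points $\xi$ at which two distinct periodic circles are tangent. Every remaining point of $\mathcal S$ lies in $Yv$ for a unique pair $(Y,v)$. This pair is constant along $U$-orbits, and ergodicity completes the proof.
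\end{proof}

\subsection{Arithmetic of periodic circles}
We call a cocompact arithmetic lattice \emph{standard} if it has a non-elementary Fuchsian subgroup. By \cite[\S10.2]{MR}, such a lattice has a subgroup $\Gamma_1$ of finite index with $\pi(\Gamma_1)\subset\operatorname{SO}(q,\mathcal O_k)$ in a suitable basis. Here $k$ is totally real, and $q$ is an anisotropic form over $k$ which is definite at all the other real places. Thus the other Galois conjugates of $\pi(\Gamma_1)$ are bounded. The circles in the packing of a carpet group are periodic, so the lattice in Theorem \ref{class} is standard.

\begin{lem}\label{liouville}
Let $\Gamma_0$ be a cocompact lattice. There are a subgroup $\Gamma_1$ of finite index, a basis of $\mathcal V$, and $D\ge0$ with the following property. Let $Q\ge2$, and form a matrix from rows of the matrices $\pi(\gamma)-I$, where $\gamma\in\Gamma_1$ and $\|\pi(\gamma)\|\le Q$. Then each of its non-zero minors has absolute value $\gg Q^{-D}$. If $\Gamma_0$ is standard, one can take $D=0$.
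\end{lem}

\begin{proof}
In the standard case the minor is an algebraic integer whose other conjugates are bounded. In general, local rigidity provides a basis in which $\pi(\Gamma_0)$ has entries in a number field \cite[\S3.1]{MR}. By cocompactness the elements in question have word length $O(\log Q)$. The minor therefore has logarithmic height $O(\log Q)$, and Liouville's inequality applies.
\end{proof}

\begin{lem}\label{tangent}
Let $\Gamma$ be contained in a standard lattice, and let $\mathcal C$ be a finite union of $\Gamma$-orbits of periodic circles.
\begin{enumerate}
\item The set $\{\pm p_C:C\in\mathcal C\}$ has no accumulation point in $\mathcal V$.
\item There is $M\ge1$ such that, for all $g\in G$ and $h>0$, at most one circle of $g^{-1}\mathcal C$ comes within distance $h$ of every point of a given real interval of length $Mh$.
\end{enumerate}
\end{lem}

\begin{proof}
Each line $\R p_C$ is the fixed space of a non-elementary subgroup of $\Gamma_1$, so it is defined over $k$. Hence, up to finitely many scalars, the vectors $p_C$ lie in $\mathcal O_k^4$ and their other conjugates are bounded. This proves (1). It also shows that the numbers $\langle p_C,p_{C'}\rangle$ have no accumulation point.

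If $C\ne C'$ and $|\langle p_C,p_{C'}\rangle|=1$, the plane spanned by $p_C$ and $p_{C'}$ is degenerate. Its radical is then an isotropic line defined over $k$, which is impossible. So $|\langle p_C,p_{C'}\rangle|$ is bounded away from $1$ for $C\neq C'$.

For (2), normalize so that $h=1$ and the interval is centered at $0$. If $M$ is large, the circles in question are close to horizontal lines of height at most $1$. Two horizontal lines have $|\langle p,p'\rangle|=1$, so (2) follows.
\end{proof}

By (1), every periodic orbit $Y\simeq\Delta\backslash H$ is properly embedded in $X$. If $\Gamma$ is convex cocompact, then so is $\Delta$, because the frames of $Y$ with both endpoints in the limit set of $\Delta$ lie in the compact set $Y\cap\Omega_0$.

\section{Rigidity of measures with many returns}

In this section we prove Theorem \ref{rigid}. Let $\mu$ be a recurrent measure and put $\kappa=\kappa(\mu)$. The elements of $AV$ that map $\mu$ to a multiple of itself form a closed subgroup $S_\mu$. \emph{We assume throughout that $V\not\subset S_\mu$.} The Lie algebra of $S_\mu$ is then conjugate under $V$ to a subalgebra of that of $A$. After replacing $\mu$ by a $V$-translate, we have
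\begin{equation}\label{stab}
S_\mu\cap\mathcal O\subset A\quad\text{for some neighborhood $\mathcal O$ of the identity.}
\end{equation}
Fix a non-negative $\varphi\in C_c(X)$ with $\mu(\varphi)=1$, and set
\[
W(x,T)=\int_{-T}^T\varphi(xu_t)\,dt .
\]

\subsection{Dynamical boxes}
For $T\ge1$ and a complex $2\times2$ matrix $b$, let $\|b\|_T$ be the largest of the numbers
\[
|b_{12}|,\quad |\Re b_{11}|,\quad |\Re b_{22}|,\quad T|\Im b_{11}|,\quad T|\Im b_{22}|,\quad T|\Re b_{21}|,\quad T^2|\Im b_{21}|.
\]
Direct multiplication gives $\|bb'\|_T\ll\|b\|_T\|b'\|_T$ uniformly in $T$. For $L\geq1$ we have $\|b\|_T\le\|b\|_{LT}\le L^2\|b\|_T$.

Let $B_T(r)$ be the image in $G$ of $\{b\in\operatorname{SL}_2(\C):\|b-I\|_T\le r\}$. It is symmetric, and $B_T(r)^2\subset B_T(O(r))$ for small $r$. Using $b_{11},b_{12},b_{21}$ as coordinates, we see that $B_T(r)$ has Haar measure $\asymp r^6T^{-4}$ in $G$, and that $H\cap B_T(r)$ has Haar measure $\asymp r^3T^{-1}$ in $H$.

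Fix a small $r>0$, depending on $\mathcal O$, and then $r'>0$ with $B_T(r')^6\subset B_T(r)$ for all $T$. Taking maximal families of disjoint translates, we obtain the following, with constants independent of $T$ and $L$:
\begin{equation}\label{pack}
\begin{aligned}
&B_T(r)\text{ is covered by $O(L^4)$ left translates of }B_{LT}(r')^2,\\
&H\cap B_T(2r)\text{ is covered by $O(L)$ left translates of }B_{LT}(r')^2.
\end{aligned}
\end{equation}

\subsection{Branching scales}
Fix a small $\epsilon>0$, and then an integer $L$ such that $L^\epsilon$ is larger than $32$ and than twice the constants in \eqref{pack}. We say that $x$ \emph{branches at $k$} if
\[
W(x,L^k)>2W(x,L^{k-1}).
\]

\begin{lem}\label{branch}
For $\mu$-almost every $x$ with $\varphi(x)>0$ and all large $m$, the point $x$ branches at no fewer than $(\kappa-2\epsilon)m$ of the integers $1,\dots,m$.
\end{lem}

\begin{proof}
It suffices to treat a set $Z\subset\{\varphi>0\}$ on which $W(x,T)\ge T^{\kappa-\epsilon}$ for all $T\ge T_0$. For $\mathcal K\subset\{1,\dots,m\}$, let $Z_{\mathcal K}$ consist of the points of $Z$ whose set of branching indices up to $m$ is $\mathcal K$. Fix $y\in X$ and let $\mathcal T=\{t:yu_t\in Z_{\mathcal K}\}$.

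Let $I$ be an interval of length $L^k/2$, where $k\le m$ and $k\notin\mathcal K$. Suppose that $\mathcal T\cap I$ contains three points at mutual distances greater than $2L^{k-1}$. The intervals of radius $L^{k-1}$ about them are disjoint, and all lie within distance $L^k$ of each of the three points. The point $t$ with the least value of $W(yu_t,L^{k-1})$ then branches at $k$, a contradiction. So $\mathcal T\cap I$ is covered by $16$ intervals of length $L^{k-1}/2$. For $k\in\mathcal K$, it is covered by $L$ such intervals. Hence
\[
\Leb(\mathcal T\cap[-L^m,L^m])\le2\cdot16^mL^{|\mathcal K|}.
\]
For $L^m\geq T_0$, the $U$-invariance of $\mu$ now gives
\begin{align*}
L^{(\kappa-\epsilon)m}\mu(Z_{\mathcal K})&\le\int_{Z_{\mathcal K}}W(x,L^m)\,d\mu(x)\\
&=\int\varphi(y)\Leb\{|t|\le L^m:yu_t\in Z_{\mathcal K}\}\,d\mu(y)\le2\cdot16^mL^{|\mathcal K|}.
\end{align*}
The union of the $Z_{\mathcal K}$ with $|\mathcal K|<(\kappa-2\epsilon)m$ therefore has measure at most $2(32L^{-\epsilon})^m$. The Borel--Cantelli lemma completes the proof.
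\end{proof}

By the theorems of Hopf and Egorov, we may fix a set $Z\subset\{\varphi>0\}$ of positive measure with three properties.
\begin{itemize}
\item The conclusion of Lemma \ref{branch} holds uniformly on $Z$.
\item $W(x,T)\to\infty$ uniformly on $Z$.
\item For all $f\in C_c(X)$, $\eta>0$, $x\in Z$ and $s\in\R$,
\end{itemize}
\begin{equation}\label{hopf}
\left|\int_0^s(f-\mu(f)\varphi)(xu_t)\,dt\right|\le\eta\left|\int_0^s\varphi(xu_t)\,dt\right|+O_{f,\eta}(1).
\end{equation}
The last property is first arranged for a countable dense family of functions, and then extended by approximation.

We call $k$ \emph{good} for $x$ if $x$ branches at $k$, $k-2$ and $k-4$.

\subsection{Drift at a good scale}

\begin{prop}\label{drift}
There is $k_0$ with the following property. Let $k\ge k_0$ be good for $x\in Z$, and put $T=L^k$. If $b\in B_T(r)$ and $xb\in Z$, then
\[
b\in(H\cap B_T(2r))\,B_{LT}(r').
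\]
\end{prop}

\begin{proof}
Suppose that there is a sequence of counterexamples with $T\to\infty$. We suppress the index and write $y=xb$. Along a subsequence,
\[
b_{11}\to\lambda,\qquad b_{22}\to\lambda^{-1},\qquad b_{12}\to\beta,\qquad Tb_{21}\to c,
\]
\[
T\Im b_{11}\to\lambda_1,\qquad T\Im b_{22}\to\lambda_2,\qquad T^2\Im b_{21}\to c_1,
\]
where all the limits except $\beta$ are real. The imaginary part of the equation $\det b=1$ gives
\begin{equation}\label{det}
\lambda\lambda_2+\lambda^{-1}\lambda_1=c\Im\beta .
\end{equation}

\textbf{Step 1:} We compute the drift. Let
\[
w(t)=\frac{b_{22}t-b_{12}}{b_{11}-b_{21}t},\qquad\sigma(t)=\Re w(t).
\]
Then
\begin{equation}\label{shear}
yu_{\sigma(t)}=xu_t\begin{pmatrix}b_{11}-b_{21}t&0\\ b_{21}&(b_{11}-b_{21}t)^{-1}\end{pmatrix}v_{-\Im w(t)}.
\end{equation}
Put $t=T\tau$. Uniformly for $|\tau|\le1$, we have $\sigma'(t)\to(\lambda-c\tau)^{-2}$ and $\Im w(t)\to(\lambda-c\tau)^{-2}P(\tau)$, where
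\[
P(\tau)=-\lambda\Im\beta+(\lambda\lambda_2-\lambda^{-1}\lambda_1+c\Im\beta)\,\tau+(\lambda^{-1}c_1-c\lambda_2)\,\tau^2.
\]
So the factor following $xu_t$ in \eqref{shear} converges uniformly to an element $q(\tau)\in AV$. Since $r$ is small, $q(\tau)\in\mathcal O$. Moreover $q(\tau)\in A$ if and only if $P(\tau)=0$.

\textbf{Step 2:} We find three zeros of $P$. Fix $j\in\{0,2,4\}$, and put $T'=TL^{-j}$ and $W=W(x,T')$. By \eqref{hopf}, along a subsequence,
\[
\frac1W\int_{-T'}^{T'}\delta_{(t/T,\,xu_t)}\,dt\longrightarrow\nu\times\mu
\]
against compactly supported continuous functions, where $\nu$ is a probability measure on $[-L^{-j},L^{-j}]$. Since $x$ branches at $k-j$, we have $\nu\{|\tau|\ge L^{-j-1}\}\ge1/2$.

Let $f\in C_c(X)$ and $F=f-\mu(f)\varphi$. By \eqref{shear}, during the interval $\sigma([-T',T'])$, which contains $0$, the orbit of $y$ spends time $O(W)$ in any fixed compact set. Applying \eqref{hopf} to $y$, we see that the integral of $F$ along this orbit over any subinterval is $o(W)$. Approximating by step functions, we get
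\[
\frac1W\int_{-T'}^{T'}\chi(t/T)\,F(yu_{\sigma(t)})\,\sigma'(t)\,dt\longrightarrow0
\]
for every continuous $\chi$. By \eqref{shear}, the limit is also equal to
\[
\int\chi(\tau)(\lambda-c\tau)^{-2}\int_XF(zq(\tau))\,d\mu(z)\,d\nu(\tau).
\]
The inner integral is continuous in $\tau$, so it vanishes on the support of $\nu$. As $f$ is arbitrary, $q(\tau)\in S_\mu$ on this support. By \eqref{stab}, the polynomial $P$ has a zero with $L^{-j-1}\le|\tau|\le L^{-j}$.

\textbf{Step 3:} The three zeros are distinct, so $P=0$. Together with \eqref{det} this gives $\Im\beta=\lambda_1=\lambda_2=c_1=0$, that is, $\|b-\Re b\|_T\to0$. Let
\[
h=(\det\Re b)^{-1/2}\Re b\in\operatorname{SL}_2(\R).
\]
Then $\|b-h\|_T\to0$, so eventually $h\in B_T(2r)$. Also
\[
\|h^{-1}b-I\|_{LT}\le L^2\|h^{-1}(b-h)\|_T\to0.
\]
This contradicts the choice of the sequence.
\end{proof}

\begin{cor}\label{cover}
For $T=L^m$, the set $Z$ is covered by $O(T^{1+9(1-\kappa)+19\epsilon})$ sets of the form $xB_T(r)$.
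\end{cor}

\begin{proof}
Partition $Z$ into at most $2^m$ classes according to the set of good indices up to $m$. Fix a class $Z'$, and let $M_k$ be the least number of sets $xB_{L^k}(r)$, with $x\in Z'$, that cover $Z'$. Since $Z$ is relatively compact, $M_{k_0}=O(1)$.

By \eqref{pack}, the set $Z'\cap xB_{L^k}(r)$ is covered by $O(L^4)$ sets $zB_{L^{k+1}}(r')^3$. If $k\geq k_0$ is good, Proposition \ref{drift} and \eqref{pack} show that $O(L)$ such sets suffice. Each of them is contained in $yB_{L^{k+1}}(r)$ for any one of its points $y$. Therefore $M_{k+1}\le\frac12L^{1+\epsilon}M_k$ if $k$ is good, and $M_{k+1}\le\frac12L^{4+\epsilon}M_k$ in any case.

By Lemma \ref{branch}, at most $3(1-\kappa+2\epsilon)m+O(1)$ indices fail to be good. Multiplying the inequalities and summing over the classes gives the result.
\end{proof}

\subsection{Conclusion}

\begin{proof}[\textbf{Proof of Theorem \ref{rigid}}]
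Let $\Gamma_1$ and $D$ be as in Lemma \ref{liouville}. Lift $\mu$ to the finite cover $(\Gamma\cap\Gamma_1)\backslash G$ and take one of the finitely many ergodic components of the lift. It has the same return exponent and projects to a multiple of $\mu$. So we may assume that $\Gamma_0=\Gamma_1$.

Choose $\theta>0$ and $\kappa_*<1$ with
\begin{equation}\label{constants}
(8+2D)\theta<1,\qquad(1+\theta)\kappa_*>1+9(1-\kappa_*).
\end{equation}
When $D=0$, the values $\theta=1/9$ and $\kappa_*=0.99$ will do. Assume that $\kappa\ge\kappa_*$ and $V\not\subset S_\mu$. By Lemma \ref{sing}, it suffices to show that a $\mu$-typical point $x=[g]$ lies in $\mathcal S$.

\textbf{Step 1:} We find many elements of $\Gamma$ which almost preserve $g(\hat\R)$. Let $T=L^m$ be large, and put $S=T^{1+\theta}$ and $g_m=ga_{\log S}$. There are $\gg S^{\kappa-\epsilon}$ times $|t|\le S$, at mutual distances at least $1$, with $xu_t\in Z$. If $\epsilon$ is small, Corollary \ref{cover} and \eqref{constants} show that at least $T^{\epsilon}$ of these points, say $xu_{t_1},xu_{t_2},\dots$, lie in one box. Thus
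\[
\gamma_igu_{t_1}b_i=gu_{t_i}\qquad\text{with }\gamma_i\in\Gamma,\quad b_i\in B_T(r)^2 .
\]
The $\gamma_i$ are distinct, because $B_T(r)^4$ contains no $u_t$ with $|t|\ge1$. Let $\Delta_m$ be the set of these elements. Since
\[
g_m^{-1}\gamma_ig_m=u_{t_i/S}\,(a_{-\log S}\,b_i^{-1}a_{\log S})\,u_{-t_1/S},
\]
every $\gamma\in\Delta_m$ satisfies
\begin{equation}\label{bounds}
\|g_m^{-1}\gamma g_m\|\ll T^\theta,\qquad\|\Im(g_m^{-1}\gamma g_m)\|\ll T^{\theta-1}.
\end{equation}
The same bounds hold for $\gamma\in\Delta_{m+1}$, as $g_m^{-1}g_{m+1}$ is a fixed element of $A$.

Elementary subgroups of $\Gamma$ are cyclic, and translation lengths in $\Gamma$ are bounded below. So an elementary subgroup has only $O(\log T)$ elements satisfying \eqref{bounds}. Hence $\Delta_m$ generates a non-elementary group.

\textbf{Step 2:} We show that these groups preserve a common circle. Write $g_m=\gamma_0k$, with $\gamma_0\in\Gamma_0$ and $k$ in a fixed compact set, and put $p=\pi(k)p_0$. Consider all rows of the matrices $\pi(\gamma_0^{-1}\gamma\gamma_0)-I$ for $\gamma\in\Delta_m\cup\Delta_{m+1}$. By \eqref{almost} and \eqref{bounds}, each row has norm $O(T^{2\theta})$, and its product with $p$ is $O(T^{2\theta-1})$.

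By Cramer's rule, every $4\times4$ minor is $O(T^{8\theta-1})$. By Lemma \ref{liouville}, a non-zero minor is $\gg T^{-2D\theta}$. So for large $m$ all $4\times4$ minors vanish, and $\Delta_m\cup\Delta_{m+1}$ fixes a non-zero vector. The fixed space of each $\Delta_m$ has dimension at most one. Therefore it is the same line $\R p_C$ for all large $m$, and $C$ is a periodic circle.

\textbf{Step 3:} We locate this circle. The rows above have rank $3$, so one of their $3\times3$ minors is $\gg T^{-2D\theta}$. By Cramer's rule again, the distance from $p$ to their common kernel is $O(T^{(6+2D)\theta-1})$, which tends to $0$. In other words, the lines $\R\pi(g_m^{-1})p_C$ converge to $\R p_0$.

Write $\pi(g^{-1})p_C=\alpha|z|^2+\Re(\beta z)+\alpha'$. Then
\[
\pi(g_m^{-1})p_C=\alpha S|z|^2+\Re(\beta z)+\alpha'/S .
\]
It follows that $\alpha=0$ and $\beta\in i\R$. So $g^{-1}C$ is a horizontal line, and $x\in\mathcal S$.
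\end{proof}

\section{Classification and equidistribution for circle packings}

In this section $\Gamma$ is as in Theorem \ref{class}. It is Zariski dense, since $\Lambda$ does not lie in a circle.

\subsection{Reformulation in terms of gaps}
Let $x\in X_+$. The components of $\C-\Lambda_x$ are round discs, one of which may be a half-plane. Their non-empty intersections with $\R$ are open intervals, which we call \emph{gaps}. For an interval $J\subset\R$, put
\[
w_x(J)=\Leb\{t\in J:\dist(t,\Lambda_x)\le1\}=\Leb\{t\in J:xu_t\in\Omega_1\}.
\]
Call a compact interval $J$ \emph{clear} if every gap meeting it has length at most $|J|/60$. Set
\[
\kappa_0=\frac{\log58}{\log60}>0.99.
\]

\begin{lem}\label{clear}
\begin{enumerate}
\item If $t\in\Lambda_x\cap\R$ and $s>0$, then one of $[t-s,t]$ and $[t,t+s]$ is clear.
\item If $J$ is clear and $|J|\ge1$, then $w_x(J)\ge|J|^{\kappa_0}/60$.
\item If $J$ is an interval meeting $\Lambda_x$ and $R\ge1$, then
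\[
\Leb\{t\in J:xu_t\in\Omega_R\}\ll R\,w_x(J).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Consider two gaps of lengths $a\le b\leq\infty$ at distance $d$ from each other. The geodesics over them lie in two of the planes spanned by the packing, so their hyperbolic distance is at least $18$. By the cross-ratio formula for this distance,
\[
\sinh^29\le\frac{d(d+a+b)}{ab}\le\frac da\Big(\frac da+2\Big).
\]
Hence
\begin{equation}\label{thick}
d\ge(\cosh9-1)\,a>4000\,a .
\end{equation}

By \eqref{thick}, at most one gap longer than $s/60$ meets $[t-s,t+s]$, and it lies on one side of $t$. This proves (1).

For (2), divide $J$ into $60$ equal parts. By \eqref{thick}, at most one gap longer than $|J|/3600$ meets $J$. It meets at most two of the parts, so at least $58$ parts are clear. Repeat until the length lies in $(1/60,1]$. A clear interval of this length lies within distance $1$ of $\Lambda_x$, and (2) follows.

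On a gap cut out by a circle $C$, the function $\dist(t,\Lambda_x)=\dist(t,C)$ is comparable to $|p_C(t)|$. It is therefore comparable to a constant multiple of the distance from $t$ to the nearest endpoint of the gap. The part of the gap inside $J$ is an interval adjacent to an endpoint, and (3) follows.
\end{proof}

If $\Lambda_x\cap\R=\emptyset$, then $\R$ lies in a half-plane bounded by a horizontal line of the packing, and so $x\in\mathcal S$. In that case the orbit $xU$ stays in some $\Omega_R$. Together with Lemma \ref{clear}, this shows that every ergodic $U$-invariant Radon measure on $X_+$ is recurrent.

\begin{proof}[\textbf{Proof of Theorem \ref{class}}]
We may assume that $\mu$ is recurrent, so that it is carried by $X_+$. If $\mu(\mathcal S)>0$, then Lemma \ref{sing}, Lemma \ref{tangent}(1) and Theorem \ref{known}(1) put us in case (2).

Suppose that $\mu(\mathcal S)=0$. By Lemma \ref{clear}, $\kappa(\mu)\ge\kappa_0$. By Theorem \ref{rigid}, there is $\lambda\in\R$ with $\mu(\Omega n_z)=e^{\lambda\Im z}\mu(\Omega)$ for all Borel sets $\Omega$ and all $z\in\C$. If $\lambda=0$, Theorem \ref{known}(2) puts us in case (3).

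Assume that $\lambda>0$; the other sign is symmetric. The sum of $\mu(\Omega_1n_{-z})$ over the points $z\in\mathbb Z[i]$ with $\lambda\Im z\ge2\log(2+|\Re z|)$ is finite. By the Borel--Cantelli lemma, for $\mu$-almost every $x$ the set $\Lambda_x$ misses a region
\[
\{z:\lambda\Im z>2\log(2+|\Re z|)+c_x\}.
\]
This region is connected, so it lies in one component of $\C-\Lambda_x$. That component must be a half-plane with horizontal boundary. Thus $x\in\mathcal S$, a contradiction.
\end{proof}

\begin{rem}
The number $60$ can be made as large as we wish by increasing the separation. So the same proof applies inside any cocompact lattice $\Gamma_0$, arithmetic or not. If a carpet group $\Gamma<\Gamma_0$ has large enough separation, in terms of $\Gamma_0$, then every recurrent measure is a multiple of $\BR$ or is carried by some $Yv$ with $Y$ periodic.
\end{rem}

\subsection{Returns near a periodic circle}
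Fix a periodic circle $C$ and $R\ge1$. Implied constants in this subsection may depend on them. Let $M$ be given by Lemma \ref{tangent} for $\mathcal C=\Gamma C\cup\mathcal P$.

The stabilizer of $C$ is convex cocompact, so its limit set is Ahlfors regular of some dimension $\delta_C\le1$ \cite{Su}. For $x=[g]\in X_+$ and $C'\in g^{-1}\Gamma C$, let $\Lambda'\subset C'\cap\Lambda_x$ be the corresponding copy of this limit set.

\begin{lem}\label{regular}
There is $K\ge1$ with the following property. If $z\in\Lambda_x$, $\dist(z,C')\le r\le\rad(C')$ and $0<r_0\le r<\infty$, then the $r_0$-covering number of $\Lambda'\cap B(z,Kr)$ is $\asymp(r/r_0)^{\delta_C}$.
\end{lem}

\begin{proof}
The point of $\mathbb H^3$ at height $r$ above $z$ lies on the geodesic from $z$ to $\infty$, and hence in the convex hull of $g^{-1}\Lambda$. It is at bounded distance from the plane spanned by $C'$. By convex cocompactness and Lemma \ref{tangent}(1), the set $(\Lambda'-z)/r$ is the finite part of the image of the limit set of $\operatorname{Stab}_\Gamma(C)$ under an element of a fixed compact subset of $G$. The claim now follows from Ahlfors regularity.
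\end{proof}

By a \emph{close interval} for $C'$ we mean a component $I$ of
\[
\{t\in\R:|p_{C'}(t)|\le2R\}
\]
which contains a point with $\dist(t,\Lambda_x)<2R$. Let $w^*(I)$ be the measure of the set of such points in $I$. Each circle has at most two close intervals.

If $|I|=\ell$ and $s\geq\ell$, then the quadratic polynomial $p_{C'}$ satisfies
\begin{equation}\label{poly}
|p_{C'}(t)|\ll(s/\ell)^2\quad\text{when }\dist(t,I)\ll s,\qquad\text{and}\qquad\rad(C')\gg\ell^2 .
\end{equation}

\begin{prop}\label{avoid}
Let $I$ be a close interval of sufficiently large finite length $\ell$.
\begin{enumerate}
\item Some point of $\Lambda_x\cap\R$ lies within distance $\ell$ of $I$.
\item If $J$ is a clear interval of length $s\ge\ell$ at distance $O(s)$ from $I$, then
\[
w^*(I)\ll(\ell/s)^{2\kappa_0-1}\,w_x(J).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use the following consequence of the concavity of $\dist(\cdot,\partial B)$ on a disc $B$. If $B$ contains a segment whose midpoint is within distance $h$ of $\partial B$, then the whole segment is within distance $2h$ of $\partial B$.

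(1) Otherwise the $\ell$-neighborhood of $I$ lies in a component $B$ of $\C-\Lambda_x$. Then both $\partial B$ and $C'$ come within $4R$ of every point of $I$, so $\partial B=C'$ by Lemma \ref{tangent}(2). Now $|p_{C'}|$ is concave on $B\cap\R$. But it is at most $2R$ on $I$ and exceeds $2R$ just beyond both ends of $I$, a contradiction.

(2) By Lemma \ref{regular} with $r=6R$, every point counted by $w^*(I)$ is at bounded distance from $\Lambda'$. The same lemma with $r=2\ell$ and $r_0=1$ then gives
\begin{equation}\label{upper}
w^*(I)\ll\ell^{\delta_C}.
\end{equation}
By \eqref{poly}, we have $|p_{C'}|\le h/2$ on $J$ for some $h\ge1$ with $h\asymp(s/\ell)^2$. Let $c$ be a large constant. If $s\le ch$, then $\ell^2\ll s$, and Lemma \ref{clear}(2) gives
\[
w_x(J)\gg s^{\kappa_0}\gg\ell\,(s/\ell)^{2\kappa_0-1},
\]
which suffices.

Assume now that $s>ch$. Since $J$ is clear, we can choose $z\in\Lambda_x$ so that $J'=[z-s/8,z+s/8]$ lies in $J$. If $C'$ belongs to the packing, we can also arrange that $J'$ misses the gap cut out by $C'$. Apply Lemma \ref{regular} with $r=s/(10K)$. We obtain $\gg(s/h)^{\delta_C}$ points $\zeta\in\Lambda'\cap B(z,s/10)$ at mutual distances at least $100Mh$.

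The gradient of $p_{C'}$ has length one on $C'$. By \eqref{poly}, it varies by $O(h/s)$ on this ball, and its horizontal component on $J$ is $O(h/s)$. Its vertical component therefore has absolute value at least $1/2$, and $|\Im\zeta|\le h$.

We claim that $\Lambda_x$ meets the interval of radius $Mh$ about $\Re\zeta$. If not, this interval lies in a component $B$ of $\C-\Lambda_x$. Since $\zeta\notin B$, both $\partial B$ and $C'$ come within $2h$ of every point of the interval. Then $\partial B=C'$ by Lemma \ref{tangent}(2), contrary to the choice of $J'$.

By Lemma \ref{clear}(1), each $\zeta$ thus yields a clear interval of length $h$ in $J$, and these intervals are disjoint. Hence
\[
w_x(J)\gg(s/h)^{\delta_C}h^{\kappa_0}\asymp\ell^{\delta_C}(s/\ell)^{2\kappa_0-\delta_C}\ge\ell^{\delta_C}(s/\ell)^{2\kappa_0-1}.
\]
Comparison with \eqref{upper} completes the proof.
\end{proof}

\subsection{Conclusion}

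\begin{thm}\label{seq}
Let $I_0$ be a compact interval with $0$ in its interior, and let $I_i=T_iI_0$ with $T_i\to\infty$. Let $x_i=[g_i]\in\Omega_0$. Suppose that for every periodic circle $C$,
\begin{equation}\label{far}
\inf_{C'\in g_i^{-1}\Gamma C}\ \max_{t\in I_i}|p_{C'}(t)|\longrightarrow\infty .
\end{equation}
Then every subsequence of the measures
\[
\mu_i=\frac1{w_{x_i}(I_i)}\int_{I_i}\delta_{x_iu_t}\,dt
\]
has a further subsequence which converges to a positive multiple of $\BR$.
\end{thm}

\begin{proof}
We have $\mu_i(\Omega_1)=1$. By Lemma \ref{clear}, we also have $\mu_i(\Omega_R)\ll R$ and $w_{x_i}(I_i)\to\infty$. So along a subsequence $\mu_i$ converges to a non-zero $U$-invariant Radon measure $\mu$ on $X_+$. By Theorem \ref{class} and ergodic decomposition, it suffices to show that $\mu(\mathcal S)=0$.

Fix a periodic orbit $Y$, with circle $C$, and fix $R\ge1$. Let $\lambda\ge1$, and let $\ell_0$ be large in terms of $\lambda$. Let $\mathcal N$ be the relatively open set of $x=[g]\in X_+$ such that $\dist(0,\Lambda_x)<2R$ and some $C'\in g^{-1}\Gamma C$ has $|p_{C'}|<2R$ on $[-\ell_0,\ell_0]$. It contains $\Omega_R\cap Y\{v_t:|t|\le R\}$. Moreover
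\[
\mu_i(\mathcal N)\le\frac{1}{w_{x_i}(I_i)}\sum_I w^*(I),
\]
where $I$ runs over the close intervals of length at least $\ell_0$ which meet $I_i$. By \eqref{poly} and \eqref{far}, all these intervals have length $o(T_i)$, uniformly.

Let $I^+$ be the $2\lambda|I|$-neighborhood of $I$. On $I^+$ we have $|p_{C'}|\ll\lambda^2$, and this bound persists up to distance $\ell_0$ from $I^+$. By Lemma \ref{tangent}(2), the intervals $I^+$ of different circles are disjoint. So every real number lies in at most two of them.

By Proposition \ref{avoid}(1) and Lemma \ref{clear}(1), each $I^+$ contains a clear interval of length $\lambda|I|$. By Proposition \ref{avoid}(2), the intervals with $I^+\subset I_i$ contribute $O(\lambda^{1-2\kappa_0})$ to $\mu_i(\mathcal N)$.

There are at most four other intervals. For these we apply Proposition \ref{avoid}(2) with a clear interval $J\subset I_i$ of length $\asymp T_i$ adjacent to $0$. Their contribution is $o(1)$.

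Therefore $\mu(\Omega_R\cap Y\{v_t:|t|\le R\})\ll\lambda^{1-2\kappa_0}$. Letting $\lambda\to\infty$ and then $R\to\infty$, we get $\mu(YV)=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{equi}}]
In (1), the set $\Lambda_x$ meets $\R$. Moving $x$ along its orbit changes the integrals by $O(1)$, so we may assume that $x=[g]\in\Omega_0$. Take $g_i=g$. If \eqref{far} fails, then by Lemma \ref{tangent}(1) a single $p_{C'}$ is bounded on $\R$. So $C'$ is a horizontal line and $x\in\mathcal S$.

In (2), take $g_i=ga_{-\log T_i}$. If \eqref{far} fails, there are circles $C'\in g^{-1}\Gamma C$ with $\max_I|p_{C'}|$ arbitrarily small. By Lemma \ref{tangent}(1), one of them is $\hat\R$, so $g(\hat\R)$ is periodic.

Thus \eqref{far} holds in both cases, and Theorem \ref{seq} applies.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{lines}}]
After a similarity, $E\subset\R$ and $0\in\Lambda$ is an interior point of $E$. For an interval $\Theta\subset[-1,1]$, let $f_\Theta([g])$ be the number of circles of $g^{-1}\mathcal P$ whose center $z$ and radius $r$ satisfy
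\[
1<r\le2,\qquad0\le\Re z<1,\qquad\Im z/r\in\Theta .
\]
On $X_+$ this function is bounded and has compact support.

Integrating the counting measure of $g^{-1}\mathcal P$ against $\BR$ gives a non-zero measure on the pairs $(z,r)$. It is invariant under translations and is multiplied by scalars under dilations, so it has the form $c\,r^\beta\,dz\,dr$. Hence $f_\Theta$ is continuous $\BR$-almost everywhere, and $\BR(f_\Theta)$ is proportional to $|\Theta|$.

Up to $O(1)$, the integral $\int_{TE}f_\Theta([a_{-\log T}]u_t)\,dt$ counts the circles of $\mathcal P$ which meet $E$, have radius in $(1/T,2/T]$, and satisfy $\Im z/r\in\Theta$. By Theorem \ref{seq}, this count tends to infinity, and its ratio to the count for $[-1,1]$ tends to $|\Theta|/2$. Summing over $T,T/2,T/4,\dots$ completes the proof.
\end{proof}

\section{Measures outside the classification}

\subsection{The groups}
Let $\Gamma'$ be a quasi-Fuchsian group with critical exponent as close to $2$ as we please \cite{BJ}. After a small deformation, no non-trivial element of $\Gamma'$ has real $\tr^2$. Normalize $\Gamma'$ so that all its non-trivial elements map $\{|z|\ge1\}$ into $\{|z|<1\}$. Then conjugate it by $z\mapsto8+\rho_0z$.

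Let $\gamma_0(z)=100z$, and for $1\le j\le4$ let
\[
\gamma_j(z)=c_j+\frac{\rho_j}{j-z},\qquad(c_1,c_2,c_3,c_4)=\Big(5,\ 6,\ 7-\frac i{10},\ 7+\frac i{10}\Big).
\]
The map $\gamma_j$ sends the exterior of $D_j^-=B(j,|\rho_j|^{1/2})$ onto $D_j=B(c_j,|\rho_j|^{1/2})$.

For small $\rho_0,\dots,\rho_4$, the combination theorem \cite{Ma} shows that
\[
\Gamma=\Gamma'*\langle\gamma_0\rangle*\dots*\langle\gamma_4\rangle
\]
is convex cocompact. It is Zariski dense, and its critical exponent is at least that of $\Gamma'$. Apart from $0$ and $\infty$, its limit set lies in the $\langle\gamma_0\rangle$-translates of the nine small discs $D_j$, $D_j^-$ and $\overline B(8,|\rho_0|)$. In particular it lies in the sector $|\arg z|\le1/50$.

Put $z_j=\gamma_j(0)$, $\lambda_j=\gamma_j'(0)$ and $\theta_*=\arg(z_4-z_3)$. Call a direction \emph{steep} if it is within $1/100$ of $\pi/2$. We choose the parameters so that
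\[
|\arg\lambda_j|<10^{-3},\qquad|\theta_*-\pi/2|<10^{-3},\qquad\arg\lambda_1>0>\arg\lambda_2,
\]
and generically subject to these conditions. This has two consequences.

First, $\log\lambda_1$ and $\log\lambda_2$ generate a dense subgroup of $\C/(\log100)\mathbb Z$. Their imaginary parts have opposite signs, so they even generate a dense semigroup.

Second, $\Gamma$ has no periodic circle. Indeed, consider an element which is not conjugate into one of the free factors. Its translation length tends to infinity as the nine discs shrink. So its $\tr^2$ is a non-constant rational function of the parameters, and is not real for generic parameters. A subgroup not conjugate into a factor contains such an element. Given the choice of $\Gamma'$, no non-elementary subgroup is Fuchsian.

\begin{lem}\label{model}
There is $c_0\in(0,1)$ such that
\[
\dist(z,\Lambda)\ge c_0\dist(z,F)\qquad(z\in\ell)
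\]
in each of the following cases:
\begin{enumerate}
\item $F$ is $\{0\}$, $\{z_1\}$ or $\{z_2\}$, and $\ell$ is a steep line through $F$;
\item $F=\{z_3,z_4\}$, and $\ell$ is the line through $F$.
\end{enumerate}
\end{lem}

\begin{proof}
The case $F=\{0\}$ is clear. In the other cases, $\ell$ meets none of the translated discs except the $D_j$ with $z_j\in F$. We have $\Lambda\cap D_j=\gamma_j(\Lambda-D_j^-)$. The circle $\gamma_j^{-1}\ell$ passes through $0$ and $j$, and is nearly vertical at these points. So it meets $\Lambda-D_j^-$ only at $0$. Thus $\ell\cap\Lambda\cap\C=F$.

Near each point of $F\cup\{\infty\}$, the set $\Lambda$ lies in a sector transverse to $\ell$. Compactness now gives the constant $c_0$.
\end{proof}

\subsection{Doubling the set of returns}
Let $g$ be a similarity whose derivative $g'$ has steep argument, and let $F\subset\R$ be a finite set containing $0$. For $0<c<c_0$ and $b>0$, call $(g,F)$ \emph{$(c,b)$-admissible} if
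\begin{equation}\label{adm}
\begin{aligned}
\dist(t,\Lambda_{[g]})&\le b&&(t\in F),\\
\dist(t,\Lambda_{[g]})&\ge c\dist(t,F)-b\qquad&&(t\in\R).
\end{aligned}
\end{equation}

\begin{prop}\label{double}
Let $(g,F)$ be $(c,b)$-admissible, and let $0<\eta<c$. There are arbitrarily large $\tau$ for which some pair $(g_*,F\cup(F+\tau))$ is $(c-\eta,b+\eta)$-admissible.
\end{prop}

\begin{proof}
For $1\le j\le4$ put $g_{j,n}(z)=z_j+\lambda_j100^{-n}g(z)$. Below, a \emph{small loss} means an arbitrarily small decrease of $c$ and increase of $b$.

\textbf{Step 1:} We have $\Lambda_{[g_{j,n}]}=\psi^{-1}(g^{-1}\Lambda)\cap\C$, where $\psi=g^{-1}\gamma_0^n\gamma_j^{-1}g_{j,n}$. For small $\sigma$, large $n$ and $|z|\le2\sigma100^n$,
\[
\psi(z)=z+O\big((1+|z|^2)100^{-n}\big),\qquad\psi'(z)=1+O(\sigma).
\]
Also $|t|\le\dist(t,F)+\max_{f\in F}|f|$. It follows that $(g_{j,n},F)$ satisfies \eqref{adm} for $|t|\le\sigma100^n$ with a small loss, provided that $\sigma$ is small and $n$ is then large.

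\textbf{Step 2:} Suppose that $j\in\{1,2\}$ and that $\lambda_jg'$ is steep. As $n\to\infty$, the line $g_{j,n}(\R)$ converges to a steep line through $z_j$. For $|t|\ge\sigma100^n$, Lemma \ref{model}(1) gives
\[
\dist(t,\Lambda_{[g_{j,n}]})\ge(c_0-o(1))|t| .
\]
So $(g_{j,n},F)$ is admissible with a small loss.

Repeating this operation, we can multiply $g'$, modulo $100^{\mathbb Z}$, by any product of $\lambda_1$'s and $\lambda_2$'s for which the final argument is steep. We order the factors so that the intermediate arguments are steep too.

Fix $\eta'>0$, small in terms of $F$, $b$ and $\eta$. By density of the semigroup, for $j=3,4$ we obtain a pair $(g^j,F)$, admissible with a small loss, and an integer $m_j$, such that
\[
\lambda_j100^{-m_j}(g^j)'=e^{i\theta_*}(1+O(\eta')).
\]

\textbf{Step 3:} Let $h_j=(g^j)_{j,n+m_j}$ for $j=3,4$. Define a similarity $g_*$ and a number $\tau>0$ by
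\[
|g_*'|=100^{-n},\qquad g_*(0)=h_3(0),\qquad g_*(\tau)=h_4(0).
\]
As $n\to\infty$, we have $\tau\to\infty$, and $g_*(\R)$ converges to the line through $z_3$ and $z_4$. For large $n$,
\[
g_*(z)=h_3\big((1+O(\eta'))z\big),\qquad g_*(\tau+z)=h_4\big((1+O(\eta'))z\big).
\]
So Step 1, applied to $g^3$ and $g^4$, gives the required inequalities within distance $\sigma100^n$ of $0$ and of $\tau$, for some fixed $\sigma>0$. For the remaining $t$, Lemma \ref{model}(2) gives
\[
\dist(t,\Lambda_{[g_*]})\ge(c_0-o(1))\dist(t,\{0,\tau\}).\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[\textbf{Proof of Theorem \ref{exotic}}]
Start from $g_0(z)=iz$ and $F_0=\{0\}$, and apply Proposition \ref{double} repeatedly with summable losses. We obtain $(c_0/4,2)$-admissible pairs $(g_k,F_k)$, where
\[
F_k=\Big\{\sum_{j\le k}\epsilon_j\tau_j:\epsilon_j\in\{0,1\}\Big\}.
\]
Each $\tau_j$ may be taken as large as we wish. We require $\tau_1\ge2$ and $\tau_{j+1}\ge10\tau_j$.

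Consider the $U$-invariant measures
\[
\mu_k=2^{-k}\int_\R\delta_{[g_k]u_t}\,dt .
\]
By \eqref{adm}, we have $\mu_k(\Omega_3)\ge2$ and $\mu_k(\Omega_R)\ll R$ for $R\ge1$. So a subsequence converges to a non-zero $U$-invariant Radon measure $\mu$ on $X_+$.

Every point $x$ of the support of $\mu$ is a limit of points $[g_k]u_{t_k}$ with $\dist(t_k,F_k)$ bounded. Hence $\Lambda_x$ satisfies the inequalities \eqref{adm} with respect to a limit $F_x$ of the sets $F_k-t_k$. Each point of $F_x$ has at least $2^j$ points of $F_x$ within distance $2\tau_j$, and at most $2^j$ within distance $\tau_{j+1}/2$. Therefore, for large $j$,
\begin{equation}\label{growth}
\Leb\{|t|\le T:xu_t\in\Omega_3\}\asymp2^j\qquad(\tau_j\le T\le\tau_{j+1}).
\end{equation}
This quantity is unbounded. So almost every ergodic component of $\mu$ is a recurrent measure, and its typical points satisfy \eqref{growth}.

Given countably many measures obtained in this way, we can choose new $\tau_j$ growing so fast that the growth in \eqref{growth} is of smaller order than for each of them. The resulting ergodic measure is singular to all of them. Hence there are uncountably many mutually singular recurrent measures.
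\end{proof}

\end{document}
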